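\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\e{\varepsilon}
\def\a{\alpha}
\def\la{\lambda}
\def\La{\Lambda}
\def\Ci{C^\infty}
\def\dist{\operatorname{dist}}
\def\Id{\operatorname{Id}}

\begin{document}

\title[Centralizers of structurally stable diffeomorphisms]
{Centralizers of structurally stable diffeomorphisms are Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $\Ci$ Axiom A diffeomorphism of a closed connected manifold. We show that a smooth map which intertwines $f$ with another diffeomorphism is determined by its jet of a fixed finite order at any one point. Hence the identity principle for the centralizer, previously known for Morse--Smale diffeomorphisms and for open dense sets of diffeomorphisms without cycles, holds for every such $f$, and the centralizer is a linear group. If $f$ also satisfies the strong transversality condition, we prove that intertwining maps of sufficiently high finite regularity are $\Ci$, and that their uniform convergence implies $\Ci$ convergence. It follows that the centralizer of every structurally stable $\Ci$ diffeomorphism is a Lie group and is closed in the group of homeomorphisms. No genericity or non-resonance condition is needed.
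\end{abstract}

\maketitle


\section{Introduction}

The centralizer of a $\Ci$ diffeomorphism $f$ of a closed manifold $M$ is the group
$$
Z(f)=\{\,h\in \operatorname{Diff}^\infty(M):\; h\circ f=f\circ h\,\}.
$$
Much of its study is motivated by Smale's question whether a typical diffeomorphism commutes only with its iterates \cite{Sm}. For an individual diffeomorphism the centralizer can be large, and there are two basic questions about it. Does it satisfy the {\em identity principle}, that is, are two elements which agree on a nonempty open set equal? Is it a {\em Lie group}? The second property does not follow from the first. For a smooth circle diffeomorphism with irrational rotation number, an element of $Z(f)$ is determined by its value at one point, yet $Z(f)$ may be uncountable and contain no flow \cite{Y}.

For hyperbolic systems these questions go back to Kopell \cite{Ko} and Anderson \cite{A}. Anderson proved the identity principle for all Morse--Smale diffeomorphisms, and showed that their centralizers are Lie groups under a linearizability condition at the saddles. For general Axiom A systems, the identity principle was obtained under genericity assumptions. Palis and Yoccoz \cite{PY} proved it for an open dense set of Axiom A diffeomorphisms with strong transversality, and Fisher \cite{F} for an open dense set of those without cycles. Bakker, Fisher, and Hasselblatt \cite{BFH} proved it for an open dense set of flows, and they trace the problem to a conjecture in \cite[p.~83]{PY}. The Lie property has recently become important in centralizer rigidity. It was established for the center-fixing part of the centralizer of certain partially hyperbolic diffeomorphisms in \cite{DWX,W}, and it was characterized among affine diffeomorphisms in \cite{DWWX}.

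In this paper we answer the first question for all Axiom A diffeomorphisms, with cycles and tangencies allowed, and the second for all structurally stable ones. To our knowledge, the Lie property is new even for Morse--Smale diffeomorphisms, where it removes Anderson's condition on the saddles. We work with arbitrary solutions of the equation
\begin{equation}\label{eq}
h\circ f=g\circ h,
\end{equation}
where $g$ is a diffeomorphism of another manifold. Theorem \ref{ident} shows that a solution is determined by a finite jet at one point. Theorem \ref{reg} shows that, for structurally stable $f$, a solution of sufficiently high finite regularity is $\Ci$, and that smooth solutions satisfy an analog of Montel's theorem. For conjugacies between Anosov diffeomorphisms, the regularity statement is due to de la Llave \cite[Section 6]{L}.

Both proofs use the fact that a hyperbolic rate, raised to a high enough power, dominates the Lipschitz constant of $g$. In Theorem \ref{ident} the power comes from a Taylor remainder. Such a comparison is the usual way to prove uniqueness of normal forms for contractions, see Sternberg \cite{St}, Guysinsky and Katok \cite{GK}, and Kalinin and Sadovskaya \cite{KS}. We apply it in a full neighborhood of an orbit, so that it also carries the transverse jets along stable and unstable manifolds, and thus from one basic set to the next.

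In Theorem \ref{reg} the power is the order of an elliptic operator. Ma\~n\'e \cite{M77} showed that Axiom A with strong transversality is equivalent to unboundedness of the orbit of every nonzero covector. We use this to construct an operator for which \eqref{eq} becomes a contraction equation for the top derivatives of $h$. For linear equations over Anosov systems, growth of covectors is known to give regularity above a threshold through radial estimates \cite{DZ,GL}. Our argument is global on $M$ and uses neither invariant foliations nor linearizing coordinates.


\section{Statements of results}

\begin{assumptions}\label{ass}
Throughout the paper,\\
$M$ and $Y$ are closed connected $\Ci$ Riemannian manifolds, and $d=\dim M$,\\
$f:M\to M$ and $g:Y\to Y$ are $\Ci$ diffeomorphisms,\\
$L\ge1$ and $K\ge 1$ are constants such that $\|Df^{\pm1}\|\le L$ and $\|Dg^{\pm1}\|\le K$.
\end{assumptions}

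We call a map $h:M\to Y$ {\em equivariant} if it satisfies \eqref{eq}. It need not be invertible, and we make no dynamical assumption on $g$.

Recall that $f$ satisfies {\em Axiom A} if its nonwandering set $\Omega$ is hyperbolic and periodic points are dense in $\Omega$. Then every $x\in M$ lies on a stable manifold $W^s(x)$ and on an unstable manifold $W^u(x)$. The {\em strong transversality condition} is
\begin{equation}\label{ST}
T_xW^s(x)+T_xW^u(x)=T_xM\quad\text{for all }x\in M.
\end{equation}
Axiom A together with \eqref{ST} is equivalent to $C^1$ structural stability \cite{R,M88}, and we call such diffeomorphisms {\em structurally stable}. They include all Morse--Smale and all Anosov diffeomorphisms.

\begin{theorem}[Identity principle]\label{ident}
Suppose that $f$ satisfies Axiom A. Then there exists $N=N(f,K)$ with the following property. If two $C^N$ equivariant maps $M\to Y$ have the same $N$-jet at some point, then they are equal.

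In particular, two elements of $Z(f)$ which agree on a nonempty open set are equal.
\end{theorem}

\begin{corollary}\label{linear}
If $f$ satisfies Axiom A, then $Z(f)$ has a faithful finite dimensional real representation which is continuous in the $\Ci$ topology. Hence every finitely generated subgroup of $Z(f)$ is residually finite, and it either is virtually solvable or contains a non-abelian free group.
\end{corollary}

\begin{theorem}[Regularity and compactness]\label{reg}
Suppose that $f$ is structurally stable.
\vskip.1cm

\noindent{\bf (1)} There exists $N=N(f,K)$ such that every $C^N$ equivariant map $M\to Y$ is $\Ci$. For equivariant $C^N$ diffeomorphisms, $N$ can be chosen to depend on $f$ only.
\vskip.1cm

\noindent{\bf (2)} If a sequence of $\Ci$ equivariant maps converges uniformly, then its limit is $\Ci$ and the sequence converges in the $\Ci$ topology.
\vskip.1cm

\noindent{\bf (3)} The space of $\Ci$ equivariant maps $M\to Y$ is locally compact in the $\Ci$ topology.
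\end{theorem}

\begin{theorem}[The centralizer is a Lie group]\label{Lie}
Suppose that $f$ is structurally stable. Then $Z(f)$ is closed in $\operatorname{Homeo}(M)$, and the $C^0$ and $\Ci$ topologies on $Z(f)$ coincide. With this topology $Z(f)$ is a finite dimensional Lie group acting smoothly on $M$. Its Lie algebra is the space of $f$-invariant $\Ci$ vector fields.
\end{theorem}

The numbers $N$ cannot be bounded in terms of the manifolds alone. For Theorem \ref{reg} this follows from de la Llave's examples on $\T^4$ \cite[Section 6]{L}, and for Theorem \ref{ident} we give an example in Section \ref{examples}. There we also show that the statement about diffeomorphisms in Theorem \ref{reg}(1) fails without strong transversality. We do not know whether $Z(f)$ is a Lie group for every Axiom A diffeomorphism.


\section{Basic sets and Sobolev norms}

In this section we state the standard results used in the proofs.
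\vskip.2cm

\noindent{\bf Basic sets.}
We refer to \cite[Chapter 3]{B}. If $f$ satisfies Axiom A, then $\Omega$ is a disjoint union of compact invariant transitive sets $\La_1,\dots,\La_m$. We denote by $W^s(\La_i)$ the set of points whose $\omega$-limit set lies in $\La_i$, and by $W^u(\La_i)$ the corresponding set for $f^{-1}$. There exists $0<\la<1$ such that the following statements hold, as do their counterparts for $W^u$ and $f^{-1}$.

\begin{itemize}
\item[(A1)] $M=\bigcup_i W^s(\La_i)$ and $W^s(\La_i)=\bigcup_{z\in\La_i}W^s(z)$.
\vskip.1cm
\item[(A2)] If $z\in\Omega$ and $x,y\in W^s(z)$, then $\dist(f^nx,f^ny)\le C(x,y)\,\la^n$ for $n\ge0$. Also, $\|Df^nv\|\to0$ as $n\to+\infty$ for each $v\in T_xW^s(z)$.
\vskip.1cm
\item[(A3)] For each $z\in\La_i$, the closure of $\bigcup_{n\in\Z}f^nW^s(z)$ contains $\La_i$.
\end{itemize}
Property (A3) is obtained by shadowing a pseudo-orbit in $\La_i$ which goes from a given point to $z$ and then follows the orbit of $z$.
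\vskip.2cm

\noindent{\bf Sobolev norms.}
Let $\Delta$ be the non-negative Laplacian on $M$ and let $A=\Id+\Delta$. We equip the Sobolev space $H^s$ with the norm $\|u\|_s=\|A^{s/2}u\|_{L^2}$, and write $\|u\|_\infty$ for the supremum norm. Scalar operators act on vector-valued functions componentwise. We will use the embedding $H^s\subset C^r$ for $s>r+d/2$, and the interpolation inequality
\begin{equation}\label{interp}
\|v\|_{s-1}\le\delta\,\|v\|_s+C(\delta,s)\,\|v\|_0,\qquad s\ge1,\quad \delta>0.
\end{equation}

Let $c$ be a smooth function with compact support in a coordinate chart, let $i\ge1$, and let $\a_1,\dots,\a_i$ be multi-indices with $|\a_1|+\dots+|\a_i|\le s$. The Gagliardo--Nirenberg--Moser inequality \cite[Chapter 13, Section 3]{T} states that
\begin{equation}\label{Moser}
\big\|\,c\,|\partial^{\a_1}v|\cdots|\partial^{\a_i}v|\,\big\|_0\le C\,\|v\|_\infty^{\,i-1}\,\|v\|_s
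\end{equation}
for all smooth $v$, with $C$ independent of $v$.

Finally, we need two facts about pseudodifferential operators \cite[Sections 5--7]{Sh}. An elliptic operator has a parametrix. If $B$ is a classical operator of order $0$ with principal symbol $b$, and $\sup|b|<\gamma$, then for each $s$ there exists $C$ such that
\begin{equation}\label{order0}
\|Bu\|_s\le\gamma\,\|u\|_s+C\,\|u\|_{s-1}\quad\text{for all }u\in H^s.
\end{equation}
This is usually stated for $s=0$. The general case follows since $A^{s/2}BA^{-s/2}$ has the same principal symbol as $B$.


\section{Proof of Theorem \ref{ident}}

We fix an integer $a\ge1$ such that
\begin{equation}\label{a}
K\la^a\le \la/L,
\end{equation}
and we define
$$
r_0=0,\qquad r_{j+1}=a\,(r_j+1),\qquad N=r_{2m},
$$
where $m$ is the number of basic sets.

Let $h_1$ and $h_2$ be $C^N$ equivariant maps. For $0\le j\le 2m$ we denote by $E_j$ the set of points where their $r_j$-jets coincide. These sets are closed, and $E_{j+1}\subset E_j$. They are $f$-invariant since $h_i=g^{\pm1}\circ h_i\circ f^{\mp1}$. We need to show that if $E_{2m}$ is nonempty then $E_0=M$.

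\subsection{Propagation of jets along invariant manifolds}

\begin{lemma}\label{leaf}
Let $z\in\Omega$ and $0\le j<2m$. If $W^s(z)$ intersects $E_{j+1}$, then $W^s(z)\subset E_j$. The same holds for $W^u(z)$.
\end{lemma}

\begin{proof}
We denote $\delta(w)=\dist(h_1(w),h_2(w))$, $\,r=r_j$, and $s=r_{j+1}=a(r+1)$. By Taylor's formula and compactness of $M$, there exists $C_1$ such that
\begin{equation}\label{taylor}
\delta(w)\le C_1\dist(w,x')^s\quad\text{for all }w\in M\text{ and }x'\in E_{j+1}.
\end{equation}
Since $h_i=g^{-n}\circ h_i\circ f^n$, we also have
\begin{equation}\label{back}
\delta(w)\le K^n\,\delta(f^nw)\quad\text{for all }w\in M\text{ and } n\ge0.
\end{equation}

Let $x\in W^s(z)\cap E_{j+1}$ and $y\in W^s(z)$. Consider any point $w\in M$, not necessarily in $W^s(z)$, with $0<\dist(w,y)\le1$. We choose $n\ge0$ so that
$$
(\la/L)^{n+1}<\dist(w,y)\le(\la/L)^n.
$$
Then (A2) gives
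$$
\dist(f^nw,f^nx)\le L^n\dist(w,y)+\dist(f^ny,f^nx)\le(1+C(x,y))\,\la^n.
$$
As $f^nx\in E_{j+1}$, inequalities \eqref{taylor} and \eqref{back} yield $\delta(w)\le C_2(K\la^s)^n$, with $C_2$ independent of $w$. Since $K\ge1$, it follows from \eqref{a} that
$$
K\la^s\le(K\la^a)^{r+1}\le(\la/L)^{r+1}.
$$
Therefore
$$
\delta(w)\le C_2\,(\la/L)^{n(r+1)}\le C_2\,(L/\la)^{r+1}\dist(w,y)^{r+1}.
$$
This holds for all $w\ne y$ near $y$, so the $r$-jets of $h_1$ and $h_2$ at $y$ coincide. Thus $y\in E_j$. For $W^u(z)$ we replace $f$ and $g$ by their inverses.
\end{proof}

We denote $S_i=W^s(\La_i)\cup W^u(\La_i)$. These sets are $f$-invariant and cover $M$.

\begin{lemma}\label{basic}
Let $0\le j\le 2m-2$. If $S_i$ intersects $E_{j+2}$, then $S_i\subset E_j$.
\end{lemma}

\begin{proof}
By (A1), the stable or the unstable manifold of some $z\in\La_i$ intersects $E_{j+2}$. By Lemma \ref{leaf} this manifold lies in $E_{j+1}$. Since $E_{j+1}$ is closed and invariant, (A3) gives $\La_i\subset E_{j+1}$. Now we apply Lemma \ref{leaf} to the stable and unstable manifolds of all points of $\La_i$.
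\end{proof}

\subsection{Passing between basic sets}

\begin{lemma}\label{graph}
Consider the graph with vertices $1,\dots,m$ in which $i$ and $i'$ are adjacent if $S_i\cap S_{i'}\ne\emptyset$. This graph is connected.
\end{lemma}

\begin{proof}
Otherwise $M$ is a disjoint union of two nonempty invariant sets $X$ and $X'$ such that each $S_i$ lies in one of them. We will show that $X$ is closed. By symmetry so is $X'$, which contradicts connectedness of $M$.

We choose open neighborhoods $U_i$ of $\La_i$ with disjoint closures so that $f(U_i)\cap U_{i'}=\emptyset$ for $i\ne i'$, and let $U=\bigcup U_i$. An orbit segment contained in $U$ then lies in a single $U_i$. If $f^ty\in\overline U_i$ for all $t\ge1$, then the $\omega$-limit set of $y$ lies in $\Omega\cap\overline U_i=\La_i$, and so $y\in S_i$. The same holds for negative iterates.

The compact set $M\setminus U$ is covered by finitely many wandering open sets, and an orbit visits each of them at most once. Hence the number of visits of an orbit to $M\setminus U$ is uniformly bounded.

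Let $x_n\in X$ converge to $x$. We list the elements of the set $\{0\}\cup\{t>0:\, f^tx_n\notin U\}$ as
$$
0=t_{n,0}<t_{n,1}<\dots<t_{n,p}.
$$
Passing to a subsequence, we may assume that $p$ does not depend on $n$, that the limits $y_l=\lim_n f^{t_{n,l}}x_n$ exist, and that each difference $t_{n,l+1}-t_{n,l}$ either is constant or tends to infinity. We may also assume that the sets $U_i$ which contain the orbit of $x_n$ between consecutive times, and after the last time, do not depend on $n$.

If $t_{n,l+1}-t_{n,l}$ is constant, then $y_l$ and $y_{l+1}$ lie on one orbit. If it tends to infinity, then the positive iterates of $y_l$ and the negative iterates of $y_{l+1}$ lie in the same $\overline U_i$, so both points are in $S_i$. In either case, $y_l\in X$ if and only if $y_{l+1}\in X$.

After the time $t_{n,p}$ the orbit of $x_n$ stays in some $U_i$. Then both $x_n$ and $y_p$ are in $S_i$, and hence $y_p\in X$. We conclude that $x=y_0\in X$.
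\end{proof}

Suppose now that $E_{2m}$ is nonempty. It intersects some $S_i$, and so $S_i\subset E_{2m-2}$ by Lemma \ref{basic}. Inductively, if $i'$ is at distance $l$ from $i$ in the graph, then $S_{i'}\subset E_{2m-2-2l}$. By Lemma \ref{graph} every vertex is at distance at most $m-1$ from $i$. Thus all the sets $S_{i'}$ lie in $E_0$, and $h_1=h_2$. This proves Theorem \ref{ident}. \qed

\subsection{Proof of Corollary \ref{linear}}

We take $N$ from Theorem \ref{ident} with $g=f$, and choose $n\ge1$ so that the set $F$ of fixed points of $f^n$ is nonempty. These points are hyperbolic, so $F$ is finite, and $Z(f)$ permutes them. Let $I\subset\Ci(M)$ be the ideal of functions whose $N$-jets vanish at all points of $F$. The formula $\varphi\mapsto\varphi\circ h^{-1}$ defines a continuous representation of $Z(f)$ on the finite dimensional space $\Ci(M)/I$.

If $h$ acts trivially, then it fixes each point of $F$ and has the same $N$-jet there as the identity. So $h=\Id$ by Theorem \ref{ident}. The remaining statements are the theorems of Malcev \cite{Ma} and Tits \cite{Ti} for finitely generated linear groups. \qed


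\section{Proofs of Theorems \ref{reg} and \ref{Lie}}

\subsection{Construction of an elliptic operator}

For $j\in\Z$ we consider the pullback of the Riemannian metric by $f^j$. The corresponding norm of a covector $\xi\in T_x^*M$ is
$$
|\xi|_j=|\,\xi\circ(D_xf^j)^{-1}|.
$$
The next lemma is the easy half of Ma\~n\'e's characterization \cite{M77}. It is the only place in this section where the dynamical assumptions on $f$ are used.

\begin{lemma}\label{covector}
There exists $n\ge1$ such that $\max_{|j|\le n}|\xi|_j\ge2|\xi|$ for all $\xi\in T^*M$.
\end{lemma}

\begin{proof}
Let $\xi\in T_x^*M$ be a unit covector. By \eqref{ST}, there is a vector $v$ tangent to $W^s(x)$ or to $W^u(x)$ with $\xi(v)\ne0$. By (A2), $\|Df^jv\|\to0$ as $j\to+\infty$ or as $j\to-\infty$. Since $|\xi(v)|\le|\xi|_j\,\|Df^jv\|$, the sequence $|\xi|_j$ is unbounded. Thus the open sets $\{\xi:\,|\xi|_j>2\}$, $j\in\Z$, cover the unit cotangent bundle, and we take a finite subcover.
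\end{proof}

We fix this $n$. Let $\Delta_j$ be the Laplacian of the pullback metric and let $A_j=\Id+\Delta_j$. Then
\begin{equation}\label{natural}
A_j(w\circ f^j)=(Aw)\circ f^j.
\end{equation}
For an integer $k\ge1$ we define
$$
P_k=\sum_{|j|\le n}A_j^k.
$$
This is a differential operator of order $2k$. By Lemma \ref{covector} its principal symbol satisfies
\begin{equation}\label{symbol}
\sum_{|j|\le n}|\xi|_j^{2k}\,\ge\,4^k\,|\xi|^{2k}.
\end{equation}

\begin{lemma}\label{parametrix}
For each $k\ge1$ there exist an operator $B_k$ of order $0$ and a smoothing operator $G_k$ such that
$$
A^k=B_kP_k+G_k\qquad\text{and}\qquad\|B_ku\|_s\le3\cdot4^{-k}\,\|u\|_s\quad\text{for }s=0,1,2.
$$
\end{lemma}

\begin{proof}
By \eqref{symbol} the operator $P_k$ is elliptic, so it has a parametrix $J$ with $JP_k=\Id+G$, where $G$ is smoothing. The operator $B=A^kJ$ has order $0$, and its principal symbol is bounded by $4^{-k}$. By \eqref{order0},
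$$
\|Bu\|_s\le2\cdot4^{-k}\,\|u\|_s+C\,\|u\|_{s-1}\quad\text{for }s=0,1,2.
$$
Let $\Pi$ be the orthogonal projection to the span of the eigenfunctions of $A$ with eigenvalues at most $t$. It is smoothing, and
$$
\|(\Id-\Pi)u\|_s\le\|u\|_s,\qquad\|(\Id-\Pi)u\|_{s-1}\le t^{-1/2}\,\|u\|_s.
$$
We choose $t$ so that $Ct^{-1/2}\le4^{-k}$, and set $B_k=B(\Id-\Pi)$ and $G_k=B\Pi P_k-A^kG$.
\end{proof}

\subsection{The equation for the top derivatives}

By Nash's theorem \cite{N} we may assume that $Y$ is isometrically embedded in some $\R^q$. Let $\pi$ be the nearest point projection to $Y$ from a tubular neighborhood. For $|j|\le n$ we fix a smooth compactly supported map $\Phi_j:\R^q\to\R^q$ which equals $g^{-j}\circ\pi$ near $Y$. At a point of $Y$ the derivative of $\pi$ is an orthogonal projection, so
\begin{equation}\label{DPhi}
\|D\Phi_j(y)\|\le K^n\quad\text{for all }y\in Y.
\end{equation}

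For a smooth map $h:M\to\R^q$ the chain rule gives
\begin{equation}\label{chain}
A^k(\Phi_j\circ h)=D\Phi_j(h)\,A^kh+Q_{j,k}(h).
\end{equation}
Using a partition of unity, we can write $Q_{j,k}(h)$ as the sum of $\Phi_j(h)-D\Phi_j(h)\,h$ and finitely many terms of the form
\begin{equation}\label{term}
c\cdot D^i\Phi_j(h)\,(\partial^{\a_1}h,\dots,\partial^{\a_i}h),\qquad i\ge2,\quad|\a_l|\ge1,\quad\sum_l|\a_l|\le2k,
\end{equation}
where $c$ is a smooth function, independent of $h$, with compact support in a chart.

\begin{lemma}\label{remainder}
Let $k>1+d/2$. Then \eqref{chain} holds for all $h\in H^{2k}$. If $s\in\{1,2\}$ and $h\in H^{2k+s-1}$, then $Q_{j,k}(h)\in H^s$.
\end{lemma}

\begin{proof}
By the choice of $k$ we have $H^{2k}\subset C^{k+1}\subset C^2$. In particular, $\Phi_j(h)-D\Phi_j(h)\,h$ is $C^2$.

A derivative of order at most $s$ of a term \eqref{term} is a sum of terms of the same form with $\sum|\a_l|\le2k+s$. Since $i\ge2$, each factor $\partial^{\a_l}h$ has order at most $2k+s-1$. Since $2k+s\le 2k+2$, at most one factor has order greater than $k+1$. Thus the norm $\|h\|_{2k+s-1}$ controls one factor in $L^2$ and all the others in $C^0$. It follows that $Q_{j,k}$ extends from smooth maps to a continuous map $H^{2k+s-1}\to H^s$. Identity \eqref{chain} extends to $H^{2k}$ by approximation.
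\end{proof}

Let $k>1+d/2$ and let $h\in H^{2k}$ be an equivariant map. Then $h=(\Phi_j\circ h)\circ f^j$, so by \eqref{natural}
$$
A_j^kh=\big(A^k(\Phi_j\circ h)\big)\circ f^j.
$$
Summing over $j$ and using \eqref{chain} we obtain $P_kh=T_h(A^kh)+R_k(h)$, where
$$
T_hu=\sum_{|j|\le n}\big(D\Phi_j(h)\,u\big)\circ f^j\qquad\text{and}\qquad R_k(h)=\sum_{|j|\le n}Q_{j,k}(h)\circ f^j.
$$
By Lemma \ref{parametrix}, the function $u=A^kh\in L^2$ therefore satisfies
\begin{equation}\label{main}
(\Id-B_kT_h)\,u=B_kR_k(h)+G_kh.
\end{equation}

The linear operator $T_h$ does not depend on $k$, while the norm of $B_k$ tends to zero. We now choose $k$ so that their product is a contraction. Let $C_f\ge1$ be a bound for the norms of the operators $u\mapsto u\circ f^j$, $|j|\le n$, on $H^0$, $H^1$, and $H^2$. We set $\kappa=(2n+1)\,C_f\,K^n$ and fix an integer $k_0=k_0(f,K)$ such that
\begin{equation}\label{k0}
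k_0>1+d/2\qquad\text{and}\qquad3\cdot4^{-k_0}\kappa\le1/2.
\end{equation}

\begin{lemma}\label{contraction}
Let $k\ge k_0$ and let $h:M\to Y$ be a $C^2$ map. Then $\|B_kT_hu\|_0\le\frac12\|u\|_0$, and $\Id-B_kT_h$ is invertible on $H^s$ for $s=0,1,2$.
\end{lemma}

\begin{proof}
For a $C^2$ matrix-valued function $b$ we have $\|bu\|_0\le\|b\|_\infty\|u\|_0$. Applying the Leibniz rule to $\nabla(bu)$ and to $A(bu)$ we also get
$$
\|bu\|_s\le\|b\|_\infty\|u\|_s+C(b)\,\|u\|_{s-1}\quad\text{for }s=1,2.
$$
We use this with $b=D\Phi_j(h)$. Together with \eqref{DPhi}, \eqref{k0}, and Lemma \ref{parametrix}, it gives
$$
\|B_kT_hu\|_0\le\tfrac12\|u\|_0\quad\text{and}\quad\|B_kT_hu\|_s\le\tfrac12\|u\|_s+C\,\|u\|_{s-1}\quad\text{for }s=1,2,
$$
where $C$ depends on $h$. We choose $\eta>0$ with $C\eta\le1/4$. Then $B_kT_h$ has norm at most $3/4$ with respect to the equivalent norm $\sum_{i=0}^s\eta^i\|u\|_i$ on $H^s$. Hence the Neumann series for $(\Id-B_kT_h)^{-1}$ converges.
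\end{proof}

\subsection{Proof of part (1): regularity}

We take $N=2k_0$, so that a $C^N$ equivariant map $h$ is in $H^{2k_0}$. Suppose that $h\in H^{2k+s-1}$ for some $k\ge k_0$ and $s\in\{1,2\}$. By Lemma \ref{remainder}, the right side of \eqref{main} is in $H^s$. By Lemma \ref{contraction}, equation \eqref{main} has a solution in $H^s$, and it has only one solution in $L^2$. Therefore $A^kh\in H^s$, that is, $h\in H^{2k+s}$.

Using this with $s=1$ and then with $s=2$, we see that $h\in H^{2k}$ implies $h\in H^{2k+2}$. By induction $h$ lies in all Sobolev spaces, and so it is $\Ci$.

Suppose that $h$ is an equivariant $C^1$ diffeomorphism. Approximating the continuous metric pushed forward by $h$, we obtain a smooth metric on $Y$ for which $\|Dh\|\le2$ and $\|Dh^{-1}\|\le2$. For this metric $\|Dg^{\pm1}\|\le4L$. So in this case we can take $N=2k_0(f,4L)$, which depends on $f$ only.

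\subsection{Proof of parts (2) and (3): compactness}

\begin{lemma}\label{apriori}
For each $k\ge k_0$ there exists $\e_k>0$ with the following property. For every smooth map $\varphi:M\to\R^q$, the set of $\Ci$ equivariant maps $h$ with $\|h-\varphi\|_\infty\le\e_k$ is bounded in $H^{2k}$.
\end{lemma}

\begin{proof}
The norms of $B_kT_h$ and of $B_k$ on $L^2$ are at most $1/2$, and $Y$ is bounded. So \eqref{main} yields
\begin{equation}\label{est1}
\|h\|_{2k}=\|A^kh\|_0\le2\,\|B_kR_k(h)+G_kh\|_0\le\|R_k(h)\|_0+C_0,
\end{equation}
where $C_0$ does not depend on $h$.

We write $h=\varphi+v$ and assume that $\|v\|_\infty\le1$. The expressions $\Phi_j(h)-D\Phi_j(h)\,h$ and the coefficients $D^i\Phi_j(h)$ in \eqref{term} are bounded independently of $h$. We substitute $\partial^{\a_l}h=\partial^{\a_l}\varphi+\partial^{\a_l}v$ in \eqref{term} and expand by multilinearity.

A product in which all $i\ge2$ factors are derivatives of $v$ has $L^2$ norm at most $C\|v\|_\infty\|v\|_{2k}$ by \eqref{Moser}, where $C$ does not depend on $\varphi$. In any other product at least one factor is a derivative of $\varphi$, so the derivatives of $v$ have total order at most $2k-1$. By \eqref{Moser} its $L^2$ norm is at most $C(\varphi)(1+\|v\|_{2k-1})$. Thus
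\begin{equation}\label{est2}
\|R_k(h)\|_0\le C_1\,\|v\|_\infty\,\|v\|_{2k}+C_2(\varphi)\,(1+\|v\|_{2k-1}),
\end{equation}
where $C_1\ge1$ depends on neither $h$ nor $\varphi$.

We set $\e_k=1/(2C_1)$. If $\|v\|_\infty\le\e_k$, then \eqref{est1}, \eqref{est2}, and \eqref{interp} give
$$
\|v\|_{2k}\le\tfrac12\|v\|_{2k}+C_3(\varphi)\,(1+\|v\|_{2k-1})\le\tfrac34\|v\|_{2k}+C_4(\varphi).
$$
Since $\|v\|_{2k}$ is finite, it is at most $4C_4(\varphi)$.
\end{proof}

Suppose that $\Ci$ equivariant maps $h_i$ converge uniformly to $h$. Given $k\ge k_0$, we choose a smooth map $\varphi$ with $\|h-\varphi\|_\infty<\e_k$. By Lemma \ref{apriori} the sequence $h_i$ is bounded in $H^{2k}$. Hence it is bounded in $C^r$ for every $r$. By the Arzel\`a--Ascoli theorem, $h$ is $\Ci$ and $h_i\to h$ in the $\Ci$ topology. This proves (2).

Let $\varphi$ be a $\Ci$ equivariant map, and consider the set of $\Ci$ equivariant maps $h$ with $\|h-\varphi\|_\infty\le\e_{k_0}$. This is a closed neighborhood of $\varphi$. It is bounded in $H^{2k_0}\subset C^1$, so every sequence in it has a uniformly convergent subsequence. By (2) this subsequence converges in the $\Ci$ topology. Thus the neighborhood is compact. This proves (3), and with it Theorem \ref{reg}. \qed

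\subsection{Proof of Theorem \ref{Lie}}

We apply Theorem \ref{reg} with $Y=M$ and $g=f$. If $h_i\in Z(f)$ converge uniformly to a homeomorphism $h$, then $h_i^{-1}$ converge uniformly to $h^{-1}$. By part (2), both $h$ and $h^{-1}$ are $\Ci$ and both sequences converge in the $\Ci$ topology. Thus $Z(f)$ is closed in $\operatorname{Homeo}(M)$ and the two topologies on it coincide.

Diffeomorphisms form an open subset of $\Ci(M,M)$. So $Z(f)$ is open in the space of $\Ci$ equivariant maps, and it is locally compact by part (3). Now we use the theorem of Bochner and Montgomery \cite{BM}, \cite[Chapter V]{MZ}: a locally compact group which acts continuously and effectively on a connected manifold by $\Ci$ diffeomorphisms is a Lie group, and the action is smooth.

It follows that the one-parameter subgroups of $Z(f)$ are exactly the smooth flows commuting with $f$. Their generators are the $f$-invariant $\Ci$ vector fields. \qed


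\section{Examples}\label{examples}

For $\beta>0$ we consider the flow $\phi^t$ on $\T^2=(\R/2\pi\Z)^2$ given by
$$
\dot x=\sin x,\qquad\dot y=-\beta^{-1}\cos x\,\sin y,
$$
and we set $f=\phi^1$. Points with $\sin x\ne0$ are wandering because of the first equation. Near the circles $x=0$ and $x=\pi$ the function $\cos y$ is monotone along orbits, and an orbit which leaves the first of these regions does not return. So $\Omega$ consists of four hyperbolic fixed points: the source $(0,\pi)$, the sink $(\pi,\pi)$, and the saddles $(0,0)$ and $(\pi,0)$. Thus $f$ satisfies Axiom A and has no cycles. Strong transversality fails along the circle $y=0$, which connects the saddles.

\subsection{The order of the jet in Theorem \ref{ident} depends on $f$}

In the coordinate $v=\cot(y/2)\in\R\cup\{\infty\}$ the second equation becomes $\dot v=\beta^{-1}v\cos x$. The function $\tau(x)=(\max\{\sin x,0\})^{1/\beta}$ satisfies the same linear equation along orbits. Hence
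$$
h(x,v)=(x,\,v+\tau(x))
$$
commutes with $f$. It is a $C^r$ diffeomorphism of $\T^2$ for every integer $1\le r<1/\beta$. It equals the identity on the open set $\{\sin x<0\}$, but not on all of $\T^2$. So any $N\ge1$ as in Theorem \ref{ident} satisfies $N\ge1/\beta$.

\subsection{Transversality is needed in Theorem \ref{reg}}

Let $\beta$ be irrational. On the invariant annulus $U=\{|y|<\pi\}$ the flow has the first integral $H=\sin x\,|\tan(y/2)|^\beta$. For a large integer $l$ we define
$$
\psi(z)=\phi^{\,H(z)^{2l}}(z),\qquad z\in U.
$$
This map commutes with $f$, and its inverse is obtained by changing the sign of the time. It is a $\Ci$ diffeomorphism of $U\setminus\{y=0\}$ and a $C^r$ diffeomorphism of $U$ for every integer $1\le r<2l\beta$. It is not $\Ci$. Indeed, where $\sin x\ne0$ the time $H(z)^{2l}$ is a smooth function of the $x$-coordinates of $z$ and $\psi(z)$, and $H^{2l}$ is not smooth across $y=0$.

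Let $Y$ be the torus with the smooth structure which is standard on $\{y\ne0\}$ and is pulled back by $\psi$ on $U$. The two structures agree on the overlap, and $f$ defines a $\Ci$ diffeomorphism $g$ of $Y$. The identity map $\T^2\to Y$ is then a $C^r$ conjugacy from $f$ to $g$ which is not $\Ci$. Since $l$ is arbitrary, this one diffeomorphism $f$ has such conjugacies for every finite $r$.


\begin{thebibliography}{DWWX26}

\bibitem[A76]{A} B. Anderson. Centralisers of $C^\infty$ diffeomorphisms. Trans. Amer. Math. Soc. 222 (1976), 97--106.

\bibitem[BFH21]{BFH} L. Bakker, T. Fisher, and B. Hasselblatt. Centralizers of hyperbolic and kinematic-expansive flows. Math. Res. Rep. 2 (2021), 21--44.

\bibitem[BM46]{BM} S. Bochner and D. Montgomery. Locally compact groups of differentiable transformations. Ann. of Math. 47 (1946), 639--653.

\bibitem[B75]{B} R. Bowen. Equilibrium states and the ergodic theory of Anosov diffeomorphisms. Lecture Notes in Math. 470, Springer, 1975.

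\bibitem[DWWX26]{DWWX} D. Damjanovi\'c, A. Wilkinson, C. Wu, and D. Xu. On ergodicity and symmetry for affine systems. arXiv:2611.14187.

\bibitem[DWX21]{DWX} D. Damjanovi\'c, A. Wilkinson, and D. Xu. Pathology and asymmetry: centralizer rigidity for partially hyperbolic diffeomorphisms. Duke Math. J. 170 (2021), 3815--3890.

\bibitem[DZ16]{DZ} S. Dyatlov and M. Zworski. Dynamical zeta functions for Anosov flows via microlocal analysis. Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 543--577.

\bibitem[F08]{F} T. Fisher. Trivial centralizers for Axiom A diffeomorphisms. Nonlinearity 21 (2008), 2505--2517.

\bibitem[GL23]{GL} Y. Guedes Bonthonneau and T. Lefeuvre. Radial source estimates in H\"older--Zygmund spaces for hyperbolic dynamics. Ann. H. Lebesgue 6 (2023), 643--686.

\bibitem[GK98]{GK} M. Guysinsky and A. Katok. Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations. Math. Res. Lett. 5 (1998), 149--163.

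\bibitem[KS17]{KS} B. Kalinin and V. Sadovskaya. Normal forms for non-uniform contractions. J. Mod. Dyn. 11 (2017), 341--368.

\bibitem[Ko70]{Ko} N. Kopell. Commuting diffeomorphisms. Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 165--184.

\bibitem[L92]{L} R. de la Llave. Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems. Comm. Math. Phys. 150 (1992), 289--320.

\bibitem[Ma40]{Ma} A. Malcev. On isomorphic matrix representations of infinite groups. Mat. Sbornik 8 (1940), 405--422.

\bibitem[M77]{M77} R. Ma\~n\'e. Characterizations of AS diffeomorphisms. Geometry and Topology, Lecture Notes in Math. 597, Springer, 1977, 389--394.

\bibitem[M88]{M88} R. Ma\~n\'e. A proof of the $C^1$ stability conjecture. Publ. Math. IH\'ES 66 (1988), 161--210.

\bibitem[MZ55]{MZ} D. Montgomery and L. Zippin. Topological transformation groups. Interscience, 1955.

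\bibitem[N56]{N} J. Nash. The imbedding problem for Riemannian manifolds. Ann. of Math. 63 (1956), 20--63.

\bibitem[PY89]{PY} J. Palis and J.-C. Yoccoz. Rigidity of centralizers of diffeomorphisms. Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989), 81--98.

\bibitem[R71]{R} J. Robbin. A structural stability theorem. Ann. of Math. 94 (1971), 447--493.

\bibitem[Sh01]{Sh} M. Shubin. Pseudodifferential operators and spectral theory. Second edition, Springer, 2001.

\bibitem[Sm98]{Sm} S. Smale. Mathematical problems for the next century. Math. Intelligencer 20 (1998), no. 2, 7--15.

\bibitem[St57]{St} S. Sternberg. Local contractions and a theorem of Poincar\'e. Amer. J. Math. 79 (1957), 809--824.

\bibitem[T11]{T} M. Taylor. Partial differential equations III. Nonlinear equations. Second edition, Springer, 2011.

\bibitem[Ti72]{Ti} J. Tits. Free subgroups in linear groups. J. Algebra 20 (1972), 250--270.

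\bibitem[W23]{W} Z. W. Wang. Local centralizer rigidity near elements of the Weyl chamber flow. arXiv:2309.07282.

\bibitem[Y95]{Y} J.-C. Yoccoz. Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle. Ast\'erisque 231 (1995), 89--242.

\end{thebibliography}

\end{document}
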